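\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb F}\newcommand{\bP}{\mathbb P}\newcommand{\bA}{\mathbb A}
\newcommand{\bD}{\mathbb D}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fq}{\mathfrak q}\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
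\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}
\newcommand{\bz}{\mathbf z}\newcommand{\bk}{\mathbf k}
\newcommand{\pD}{{}^p\!D}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Wh}{Wh}\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Weighted low-lying zeros and moments over function fields]{Weighted low-lying zeros and all moments of $L$-functions of prime level over function fields}
\author{Claude}
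\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the cuspidal automorphic representations $\pi$ of $\PGL_2$ over $\bF_q(t)$ of prime conductor $\fq$, where $q$ is fixed and $\deg\fq\to\infty$. For every $r\geq1$ and $\alpha<2$, we prove that the low-lying zeros weighted by $L(1/2,\pi)^r$ have the density conjectured by Fazzari, for Fourier support in $(-\alpha,\alpha)$, provided that the characteristic is large in terms of $r$ and $\alpha$. We deduce this from the moment conjecture of Conrey, Farmer, Keating, Rubinstein and Snaith for this family, which we prove under the same proviso, with shifts, twists and a power saving.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
According to Katz and Sarnak \cite{KS}, the zeros near the central point in a family of $L$-functions should be distributed like the eigenvalues near $1$ in a classical compact group. Fazzari \cite{Faz} conjectured that this remains true when each $L$-function is counted with the weight $L(1/2)^r$. For an orthogonal family his limiting density can be written as
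\begin{equation}\label{Wr}
W_r(x)=\pi^2|x|\int_0^1uJ_{r-1/2}(\pi|x|u)^2\,du
\end{equation}
(see Lemma \ref{lem:bessel}). He confirmed this for $r\leq4$ in a family of quadratic twists, assuming the Riemann Hypothesis and the Ratios Conjecture.

For modular forms of large level, the case $r=1$ is due to Knightly and Reno \cite{KR}. Wei, Yang and Zhao \cite{WYZ} treated Hilbert modular forms for $r=1,2,3$, with Fourier support bounded by $1/2$, $1/4$ and $1/2$ respectively. For general $r$ they stated conjectures on the weighted density and on the weighted distribution of Hecke eigenvalues \cite[Conjectures A and B]{WYZ}. They derived both from a twisted form \cite[Conjecture 5.2]{WYZ} of the moment conjecture of \cite{CFKRS}. The moment conjecture is the real obstacle, and over number fields it is accessible only for small $r$.

Over a fixed large finite field, all moments of quadratic Dirichlet $L$-functions were obtained by Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} together with Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}. Wang \cite{Wang} extended this to ratios. Earlier, Sawin \cite{Saw1} had reduced the moment conjecture for certain Dirichlet characters to a hypothesis on the vanishing of cohomology. In these works the family is the set of rational points of a variety carrying a local system. No such description is available for the cusp forms of a given prime level, which form the direct analogue of the family in \cite{WYZ}. This is the family that we treat.

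\subsection{Main Results}
Let $F=\bF_q(t)$ have characteristic $p$, and let $\fq$ be a place of degree $d=n+4$. Let $\cF(\fq)$ be the set of cuspidal automorphic representations of $\PGL_2(\bA_F)$ of conductor $\fq$. By the theorems of Drinfeld and Deligne (see \cite{Laf,Del}), each $\pi\in\cF(\fq)$ determines a conjugacy class $\Theta_\pi$ in $O(n)$ such that
\[
L(s,\pi)=L_\pi(q^{1/2-s}),\qquad L_\pi(z)=\det(1-z\Theta_\pi),\qquad z^nL_\pi(1/z)=\epsilon_\pi L_\pi(z).
\]
A \emph{test function} is a Schwartz function $\Phi$ for which $\hat\Phi$ has compact support. We put
\begin{equation}\label{explicit}
D(\pi;\Phi)=\sum_{L(1/2+i\gamma,\pi)=0}\Phi\Big(\frac{\gamma\log q^n}{2\pi}\Big)=\frac1n\sum_{m\in\mathbb Z}\hat\Phi\Big(\frac mn\Big)\tr\Theta_\pi^m .
\end{equation}

We write $\langle\,\cdot\,\rangle$ for either of two probability averages over $\cF(\fq)$, and all theorems hold for both. The \emph{harmonic} average has weights proportional to $L(1,\pi,\Ad)^{-1}$. In that case $\mu_v$ denotes the Sato--Tate measure $\mu_\infty$ on $[-2,2]$ for every place $v$. The \emph{natural} average has equal weights. In that case, with $|v|=q^{\deg v}$,
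\[
d\mu_v(x)=\frac{1+|v|^{-1}}{(1+|v|^{-1})^2-x^2|v|^{-1}}\,d\mu_\infty(x).
\]

\begin{thmx}\label{thmA}
Let $r\geq1$ and $0<\alpha<2$. There is $p_0=p_0(r,\alpha)$ such that, for every fixed $q$ of characteristic $p\geq p_0$ and every test function with $\supp\hat\Phi\subset(-\alpha,\alpha)$,
\[
\lim_{\deg\fq\to\infty}\frac{\langle L(1/2,\pi)^rD(\pi;\Phi)\rangle}{\langle L(1/2,\pi)^r\rangle}=\int_{\mathbb R}\Phi(x)W_r(x)\,dx .
\]
\end{thmx}

\begin{remark}
The admissible support does not shrink as $r$ grows. It extends past the discontinuities of $\hat W_r$ at $\pm1$, up to the range obtained in \cite{ILS} for the unweighted family over $\mathbb Q$ under GRH.
\end{remark}

The next result is the analogue of \cite[Conjecture B]{WYZ}.

\begin{thmx}\label{thmB}
Let $r\geq1$, and fix $q$ of characteristic $p\geq p_0(r)$. For every place $\fp$ and every continuous function $\phi$,
\[
\lim_{\deg\fq\to\infty}\frac{\langle L(1/2,\pi)^r\phi(\lambda_\pi(\fp))\rangle}{\langle L(1/2,\pi)^r\rangle}=\int\phi\,d\mu_{\fp,r},
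\]
where $\mu_{\fp,r}$ is the probability measure proportional to $(1-x|\fp|^{-1/2}+|\fp|^{-1})^{-r}d\mu_\fp(x)$.
\end{thmx}

Both theorems come from a moment formula. Let the $\lambda(v)$ be independent random variables with laws $\mu_v$. Define $\lambda(\fn)$ for effective divisors $\fn$ by the Hecke relations, and let $L(z)=\sum_\fa\lambda(\fa)(z/\sqrt q)^{\deg\fa}$. For small $\bz=(z_1,\dots,z_r)$ and $y$, define $G$ and $A$ by
\[
G(\fn;\bz;y)=\mathbf E\Big[\lambda(\fn)\frac{L(z_1)\cdots L(z_r)}{L(y)}\Big]=\frac{\prod_i(1-z_iy)}{(1-y^2)\prod_{i<j}(1-z_iz_j)}\,A(\fn;\bz;y).
\]
Expanding the Euler factors to third order shows that $A$ is holomorphic for $|z_i|,|y|<q^{1/4}$, and is $O(C^{\deg\fn})$ for $|z_i|,|y|\leq q^{1/8}$. For $S\subset\{1,\dots,r\}$ put $z_S=\prod_{i\in S}z_i$, and let $\bz^S$ be $\bz$ with the coordinates in $S$ inverted. Write $1/L_\pi(y)=\sum_mh_m(\Theta_\pi)y^m$, and let $[y^m]$ extract the coefficient of $y^m$.

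\begin{thmx}\label{thmC}
Let $r\geq1$ and $0<\alpha<2$. There are $p_0$ and $\delta>0$ such that, if $p\geq p_0$, $\deg\fn\leq\delta n$, $0\leq m\leq\alpha n$ and $1/2\leq|z_i|\leq2$, then
\begin{equation}\label{recipe}
\Big\langle\lambda_\pi(\fn)h_m(\Theta_\pi)\prod_{i=1}^rL_\pi(z_i)\Big\rangle=[y^m]\sum_{|S|\ \mathrm{even}}z_S^n\,G(\fn;\bz^S;y)+O(q^{-\delta n}).
\end{equation}
\end{thmx}

\begin{remark}
The apparent poles in $\bz$ cancel. For $m=0$ the main term is the one given by the recipe of \cite{CFKRS}, and \eqref{recipe} is the analogue of \cite[Conjecture 5.2]{WYZ} for twists of degree at most $\delta n$. In particular $\langle L(1/2,\pi)^r\rangle$ is a polynomial in $n$ of degree $r(r-1)/2$, up to $O(q^{-\delta n})$.
\end{remark}

\begin{remark}
As in \cite{BDPW,MPPRW}, we do not obtain a single $q$ that works for all $r$. We also need the characteristic, and not only $q$, to be large. We prove nothing for support beyond $2$, or over number fields.
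\end{remark}

The main work is the following estimate. Here $s_\mu$ is the Schur function of a partition $\mu$ with $\ell(\mu)$ parts.

\begin{thmx}\label{thmD}
Let $r\geq1$ and $0<\eta<1$. There are $p_0$ and $\delta>0$ such that, if $p\geq p_0$, $\mu_1\leq r$, $\ell(\mu)\leq(1-\eta)n$, $m\leq(2-\eta)n$ and $\deg\fn\leq\delta n$, then
\[
\langle\epsilon_\pi\lambda_\pi(\fn)h_m(\Theta_\pi)s_\mu(\Theta_\pi)\rangle\ll q^{-\delta n}.
\]
\end{thmx}

\subsection{Method of Proof}
Theorem \ref{thmD} imitates the fact that $\int_{O(n)}\det(g)s_\mu(g)\,dg=0$ when $\ell(\mu)<n$. Together with the functional equation, it determines every coefficient of the moment that is beyond the reach of the Petersson formula. The use of irreducible characters in moment problems is taken from \cite{Saw1,BDPW}.

We write the average in Theorem \ref{thmD} as an exponential sum over a Hecke correspondence and apply the principle of stationary phase. (Vanishing cycles were applied to sums over short intervals in \cite{Saw2}.) The critical locus is finite over the space of quadratic differentials with simple poles at $\fq$. Its dimension is too large for a direct bound to save anything, so we must show that its cohomology vanishes in the top $\delta n$ degrees. Such a differential has $n$ zeros. We compute the vanishing cycles where two zeros collide, and find the Pl\"ucker relations. The Pl\"ucker algebra is Koszul, so these relations define a perverse sheaf on the whole space of divisors. Its $\mu$-part vanishes wherever more than $\ell(\mu)$ zeros collide, and Artin's vanishing theorem then gives what we need.

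\subsection{Paper Outline and Notations}
In \S\ref{sec:spec} we collect the spectral estimates. In \S\ref{sec:phase} we find the critical locus, in \S\ref{sec:local} we compute the vanishing cycles, and in \S\ref{sec:van} we prove the vanishing of cohomology. Theorems \ref{thmD} and \ref{thmC} are proved in \S\ref{sec:mom}, and Theorems \ref{thmB} and \ref{thmA} in \S\ref{sec:zeros}.

We assume that $p$ and $n$ are large in terms of $r$ and $\eta$ (or $\alpha$). The positive constants $C$ and $\delta$ depend only on these parameters and may change from line to line. A quantity is \emph{negligible} if it is $O(C^nq^{-\delta n})$. It is then $O(q^{-\delta n/2})$ once $p_0$ is large enough. We fix a nontrivial additive character $\psi$ of $\bF_q$ and a binary form $N$ with divisor $\fq$.

Sheaves are $\ell$-adic and cohomology is taken over $\overline\bF_q$. We use the standard results of \cite{BBD,Del} freely. In particular, if $\cG\in\pD^{\leq0}$ and $S$ is locally closed, then $H^i_c(S,\cG)=0$ for $i>\dim S$. An upper bound for the degrees of $H^*_c$ may be checked on strata, or on the fibres of a map to $S$ at the cost of $2\dim S$.

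\section{Hecke Operators and the Petersson Formula}\label{sec:spec}

A \emph{parabolic bundle} is a rank two bundle on $\bP^1$ with a line in the fibre at each geometric point of $\fq$. Let $\Bun$ be the stack of parabolic bundles modulo twists by line bundles. Then $L^2(\Bun(\bF_q))$, with masses $1/|\mathrm{Aut}|$ and inner product $(\,,)$, is the space of automorphic forms of level $\fq$. It carries normalized Hecke operators $\lambda(\fa)$ for $\fa$ prime to $\fq$, and the Atkin--Lehner involution $\epsilon$. Its new part has a basis indexed by $\cF(\fq)$, on which $\epsilon$ acts by $\epsilon_\pi$. Its old part consists of unramified Eisenstein series and one-dimensional representations.

Fix a place $o$ of degree one. Define operators $e_a$, $h_m$ and $e_a^+$ by
\begin{gather*}
L^\fq(z)=\sum_{(\fa,\fq)=1}\lambda(\fa)(z/\sqrt q)^{\deg\fa}=\sum_a(-z)^ae_a,\qquad 1/L^\fq(y)=\sum_mh_my^m,\\
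(1-\sqrt q\,\lambda(o)z+qz^2)\,L^\fq(z)=\sum_a(-z)^ae_a^+ .
\end{gather*}
With $\mu'$ the conjugate partition, put $s_\mu=\det(e_{\mu'_i-i+j})$ and $s^+_\mu=\det(e^+_{\mu'_i-i+j})$.

\begin{lemma}\label{lem:norm}
If $\mu_1\leq r$ and $m,\ell(\mu),a,\deg\fn\leq2n$, then
\[
\|\lambda(\fn)h_ms_\mu^+\|\leq C^nq^{r+1+(\deg\fn)/2},\qquad\|e_a\|\leq C^nq^a .
\]
This remains true if $\fq$ is any squarefree divisor of degree $d$ prime to $o\fn$.
\end{lemma}

\begin{proof}
On a cusp form, $L^\fq$ is a polynomial of degree $O(n)$ whose inverse roots have modulus at most $1$. A non-cuspidal representation has Satake parameters $u^{\pm\deg v}$ with $|u|=1$ or $u=\pm\sqrt q$. Its full $L$-series is $\prod_\pm(1-u^{\pm1}z\sqrt q)^{-1}(1-u^{\pm1}z/\sqrt q)^{-1}$, and the factor at $o$ cancels the terms with $z\sqrt q$. So in every case, the generating series of $e_a^+$ and of $h_m$ are products of $O(n)$ factors $(1-\beta z)^{\pm1}$ with $|\beta|\leq1$ and at most one quadratic with coefficients $O(q)$. The bounds follow.
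\end{proof}

For $s\in H^1(\cO(-2))=\bA^1$, let $\cE_s$ be the corresponding extension of $\cO(1)$ by $\cO(-1)$, with a splitting over $\bA^1$. For $\xi\in\bA^d$, give it the lines of slope $\xi$ at $\fq$, where $\xi=0$ means the subbundle $\cO(-1)$. This defines a smooth map
\[
U=\{(s,\xi)\}=\bA^{1+d}\longrightarrow\Bun,
\]
which is invariant under the action $(s,\xi)\mapsto(us,u^{-1}\xi)$ of $\Gm$. Let $\cW$ be the vector representing the first Whittaker coefficient $\phi\mapsto\sum_s\psi(s)\phi(s,0)$.

\begin{lemma}\label{lem:pet}
\emph{(a)} If $\fa$ is prime to $\fq$ and $\deg\fa\leq2n$, then $(\lambda(\fa)\cW,\cW)$ equals $q$ for $\fa=1$ and $0$ otherwise.

\emph{(b)} The old part of $\cW$ has squared norm $O(q^{1-n})$. Hence, for $H$ in the algebra generated by the $\lambda(\fa)$ and $i=0,1$, the harmonic average satisfies
\[
\langle\epsilon_\pi^iH(\pi)\rangle=q^{-1}(H\epsilon^i\cW,\cW)+O(q^{-n}\|H\|).
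\]
\end{lemma}

\begin{proof}
(a) We must sum $\psi(s'-s)$ over parabolic maps $\cE_s\to\cE_{s'}(m)$, up to scalars, whose determinant has divisor $\fa$. Here $2m=\deg\fa$. The lower left entry has degree $m+2<d$ and vanishes at $\fq$, so it is zero. If $m\geq1$, the number of triangular maps with given diagonal does not depend on $s$, because $H^1(\cO(m-2))=0$. If $m=0$, the sum is $\sum_s\sum_{u\neq0}\psi(us-s)=q$.

(b) Let $P$ be the projection to level one. Counting isomorphisms between the bundles $\cE_s$ gives $\|P\cW\|^2\ll q^{5-d}$. The Atkin--Lehner transform of $\cE_s$ has underlying bundle $\cO(d-1)\oplus\cO(1)$ for every $s$, so $P\epsilon\cW=0$. In a tempered unramified representation, the vectors of level $\fq$ are spanned by a unit spherical vector and its image under $\epsilon$, and these have inner product $O(q^{-d/2})$. On one-dimensional representations $P=1$. This proves the first claim. The second follows, since by Rankin--Selberg unfolding the squared norm of the $\pi$-component of $\cW$ is proportional to $L(1,\pi,\Ad)^{-1}$.
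\end{proof}

\section{Stationary Phase on the Hecke Correspondence}\label{sec:phase}

\subsection{Vanishing Cycles}
Let $\Psi$ denote nearby cycles at $\tau=0$, and let $\cL_\psi$ be the Artin--Schreier sheaf. For a complex $\cG$ and a function $\Omega$ on a variety, put
\[
\varphi_\Omega(\cG)=\Psi\big(\cG\otimes\cL_\psi(\Omega/\tau)\big).
\]
We use three known facts.

\begin{enumerate}
\item[(V1)] $\Psi$ preserves perversity, and commutes with duality, proper direct image, smooth inverse image and external products \cite[\S4]{Ill}. In particular $\varphi_{\Omega_1+\Omega_2}(\cG_1\boxtimes\cG_2)=\varphi_{\Omega_1}(\cG_1)\boxtimes\varphi_{\Omega_2}(\cG_2)$.
\item[(V2)] Let $(g,h):Z\to S\times\bA^1$ be smooth and let $\rho$ be a function on $S$. Then $\Psi$ kills $g^*\cG\otimes\cL_\psi(h/\rho\tau)$, extended by zero across $\rho=0$. This holds because the extension by zero of $\cL_\psi(h/\tau')$ is universally locally acyclic over the $\tau'$-line \cite[1.3.1.2]{Lau2}. In particular $\varphi_h(g^*\cG)=0$.
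\item[(V3)] If $\Gm$ acts linearly on $V$ with positive weights prime to $p$, then $R\Gamma_c(V,\Psi(\cG(\tau^{-1}\cdot v)))=R\Gamma_c(V,\cG)$. Indeed, taking roots of the coordinates reduces to the case where all weights are $1$. The nearby cycles of the extension by zero then vanish on the hyperplane at infinity, because Verdier's specialization restricts on the zero section to the original complex \cite[\S8, (SP5)]{Ver}.
\end{enumerate}

Let $V=\bA^{2d}$ be dual to the space of pairs $(\xi,\xi')$. On $U^2\times V$ consider
\[
\Omega=s'-s+\beta(\xi,\xi'),\qquad\beta\in V.
\]
For a $\Gm^2$-equivariant complex $\cK$ on $U^2$, put
\[
\Wh(\cK)=R\Gamma_c\big(\{\xi=\xi'=0\},\cK\otimes\cL_\psi(s'-s)\big),\qquad\mathsf F(\cK)=\varphi_\Omega(\cK)[2d].
\]
The functor $\mathsf F$ preserves perversity.

\begin{lemma}\label{lem:wh}
$\mathsf F(\cK)$ is supported on $0\times V$, and $H^i_c(V,\mathsf F(\cK))\cong H^{i-2d}\Wh(\cK)$.
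\end{lemma}

\begin{proof}
First let the coefficients $\gamma\in\bA^2$ of $(s,s')$ vary as well, so that $\Omega$ is the full pairing of $U^2$ with its dual. Near any point of the projective closure of $U^2$ other than $0$, divide $\Omega$ by a suitable coordinate of $U^2$. Then (V2) shows that the nearby cycles vanish there. So $\varphi_\Omega(\cK)$ is supported over $0$ and equals $\Psi(\hat\cK(\gamma/\tau,\beta/\tau))$, where $\hat\cK$ is the unshifted Fourier transform. Over $\gamma\in\Gm^2$ the torus action makes everything a product, so we may fix $\gamma=(-1,1)$. It also gives $\hat\cK(\gamma/\tau,\beta/\tau)\cong\hat\cK(\gamma,\beta/\tau^2)$. Now apply (V3) and Fourier inversion in $\beta$.
\end{proof}

\subsection{Laumon's Sheaf}\label{sec:laumon}
Fix $a\geq0$ and $\fn$ prime to $\fq$ with $a+\deg\fn\equiv n\bmod2$. (For the other parity, the matrix coefficients that we need are zero.) Let $Z\to U^2$ be the projective scheme of nonzero maps $M$, up to scalars, from the first bundle to a twist of the second, which at $\fq$ kill the first line and have image in the second. We write $\det M=-Nf$, and choose the twist so that $\deg f=a+\deg\fn$. Let $\jmath:Z^*\to Z$ be the open set where $f\neq0$.

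On $Z^*$ we have $M=M'\Pi$, where $\Pi$ is the Atkin--Lehner modification and $M'$ is an injective map of parabolic bundles. The cokernel of $M'$ gives a smooth map to the smooth stack $\Coh$ of parabolic torsion sheaves \cite{Hei}. A \emph{chain} of type $(a_1,\dots,a_l)$ is a factorization $M'=M_l\cdots M_1M_0$ through parabolic bundles, where $\det M_0$ has divisor $\fn$ and $f_i=\det M_i$ has degree $a_i$. It is \emph{full} if every $a_i$ is $1$.

Where $f$ is prime to $N$, the space of chains is rationally smooth and the map forgetting the chain is small. Indeed, for fixed $f_1,\dots,f_l$ it is a product of convolution maps for the affine Grassmannian, which are semismall. Hence the symmetric group $S_a$ acts on the direct image of the constant sheaf on full chains. Let $E$ be a $\overline{\mathbb Q}_\ell$-vector space of large dimension. Tensor this direct image with $E^{\otimes a}$, take $S_a$-invariants, and form the intermediate extension to $\Coh$. We obtain a complex $\cS$ with an action of $\GL(E)$. For $\fn=1$ it is the sheaf of Laumon \cite{Lau1} and Heinloth \cite{Hei} attached to the constant local system $E$. It is pure and perverse up to a shift, and it is an external product over disjoint parts of the divisor of $f$.

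Let $E_\mu$ be the irreducible representation of $\GL(E)$ whose diagram has columns $\mu_1,\mu_2,\dots$. It is the Cartan (highest weight) component of $\bigotimes_i\Lambda^{\mu_i}E$. A subscript $\mu$ on a sheaf denotes the multiplicity space of $E_\mu$. We twist duals by the transpose inverse, so that duality preserves $\mu$-parts. We shall often use the following fact:
\begin{equation}\label{LR}
\text{if $E_\mu$ occurs in $E_\nu\otimes(\text{a polynomial representation})$, then $\ell(\nu)\leq\ell(\mu)$.}
\end{equation}

Away from $\fq$, the weight spaces of $\cS$ count chains. So, where $f$ is prime to $N$, the sum over $M$ of
\begin{equation}\label{kernel}
(-q)^{-a}q^{-(\deg\fn)/2}\tr(\mathrm{Frob},(\cS_\mu)_M)
\end{equation}
is the kernel of $\lambda(\fn)s_\mu\epsilon$. If we also factor $M_0$ into steps of degree one, then the space of chains is smooth everywhere, being a tower of parabolic Quot schemes of a curve. By the decomposition theorem, $\cS_\mu$ is a direct summand of the direct image of the constant sheaf on this space, both for type $\mu'$ and for full chains.

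Until the end of \S\ref{sec:van}, we shift $\varphi_\Omega(\cS)$ so that it is perverse.

\subsection{The Critical Locus}

\begin{lemma}\label{lem:crit}
At every point of the support of $\varphi_\Omega(\jmath_!\cS_\mu)$ in $Z\times(V\setminus0)$, we have $s=s'=0$, $\xi=\xi'=0$, and
\[
M=\begin{pmatrix}Nx&cw\\Nc&Nx\end{pmatrix},\qquad f=c^2w-Nx^2=\fn f_1\cdots f_{\mu_1},\qquad f_i\mid w,\quad\deg f_i=\mu'_i .
\]
Here $x,c,w$ are binary forms with $c,w\neq0$ and $\deg w=n$, and $w$ and $\beta$ determine each other. The support is finite over $V\setminus0$. Its part with $x\neq0$ has dimension at most $n/2+2(\deg f)/p+1$.
\end{lemma}

\begin{proof}
By (V2), $d\Omega$ must kill every local one-parameter deformation of the identity of $Z\times V$ that preserves the sheaf. Translating $\beta$ gives $\xi=\xi'=0$, and the torus gives $s=s'=0$. Moving along the fibres of $U\to\Bun$ shows that $d\Omega=\phi'-\phi$, where $\phi$ and $\phi'$ are cotangent vectors of $\Bun$ at the two bundles. These are Higgs fields on $\cO(-1)\oplus\cO(1)$ with strictly triangular residues at $\fq$. Thus
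\[
\phi=\mat0{w/N}10dt,\qquad\phi'=\mat0{w'/N}10dt,\qquad\deg w=\deg w'=n,
\]
and $\beta$ corresponds linearly and injectively to $(w,w')$. If $w\neq0$, then $w/N$ has a simple pole, so $\phi$ has no invariant line.

Suppose that $f=0$. Take a general point of $\bP^1$, with local coordinate $t$. On a neighbourhood in $Z$, trivialize the bundles near this point so that $M=\diag(1,f)$. Reglue the target by $1+ut^{-1}e_{12}$ and the source by $1+uft^{-1}e_{12}$, where $u$ is the parameter. This preserves $f$ and the cokernel, and it lifts \'etale locally to $U^2$. It shows that $\phi'$ preserves the image of $M$. The transposed regluing shows that $\phi$ preserves the kernel. Hence $\beta=0$, a contradiction.

So $f\neq0$, and our point lies under a critical point of $\Omega$ on the smooth space of chains of type $\mu'$. Regluing all bundles at a general point gives $\phi'M=M\phi$. Therefore $w=w'$ and $M$ has the stated form. At any point $v$, trivialize the parabolic bundles in the chain, and let $\mathfrak O$ be their local endomorphism ring. For $i\geq1$ we may vary $M_i$ freely in $\mathfrak O$. This reglues the target by $\dot MM^{-1}$ and changes $\Omega$ by $\Res_v\tr(\phi'\dot MM^{-1})$. So $M_i^{-1}$ times a conjugate of $\phi'$ lies in the dual lattice $\Pi^{-1}\mathfrak O\,dt$. Taking determinants gives $f_i\mid w$. If $c=0$, then $N\mid f$ and so $N\mid w$, which is impossible.

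Given $w$, there are finitely many choices for the divisor of $x+c\sqrt{w/N}$ on the irreducible double cover of $\bP^1$. This proves finiteness.

Finally, suppose that $x\neq0$. Put $\rho=-Nx^2/f$, so that $\rho-1=-c^2w/f$. At a simple zero of $Nw$, the orders of $Nx^2$ and $c^2w$ have different parities, so $\rho$ is regular. Hence every pole of $\rho$ lies in $\fq\fn$ or is a multiple zero of $w$. Fix the multiplicities of the zeros and poles of $\rho$ and $\rho-1$. Fix also the positions of those in $\fq\fn$, of the multiple zeros of $w$, and of the zeros of $\rho(\rho-1)$ of order divisible by $p$. This takes at most $n/2+2(\deg f)/p$ parameters. For a first order deformation $\dot\rho$ respecting these data, we have
\[
\Big(\frac xc\cdot\frac{\dot\rho}\rho\Big)^2=\frac wN\cdot\frac{\dot\rho}\rho\cdot\frac{\dot\rho}{\rho-1}.
\]
The three factors on the right have only simple poles, at disjoint sets of points. So $x\dot\rho/(c\rho)$ is a regular section of $\cO(-2)$, and $\dot\rho=0$. The remaining zeros of $\rho(\rho-1)$ therefore have finitely many possible positions. They include all simple zeros of $w$ that we have not fixed. This gives the dimension bound.
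\end{proof}

Let $Y\subset Z^*$ be the locus where $\xi=\xi'=0$ and the lower left entry $Nc$ of $M$ is nonzero. In local splittings of $\cE_s$ and $\cE_{s'}$ we have $M=\mat{Nx}b{Nc}{Ny}$, with $x$ and $y$ well defined modulo $c$. Away from $c=0$ there are unique splittings with $x=y=0$. Comparing the splittings gives $s'=\Res x/c$ and $s=-\Res y/c$, where $\Res$ is the sum of the residues at the zeros of $c$. Thus $Y$ consists of the tuples $(c,f,x\bmod c,y\bmod c)$, up to scaling, such that
\begin{equation}\label{Y}
Nxy\equiv-f\pmod c,\qquad\text{and}\qquad\Omega=\Res\frac{x+y}c\,dt .
\end{equation}

The map $Y\to\Coh$ is smooth: given any deformation of the local matrices, Weierstrass preparation and a rescaling of the rows produce a deformation in $Y$. Hence $Z^*\to\Coh\times\{(\xi,\xi')\}$ is smooth near $Y$. By (V2) there are no nearby cycles at $\beta=\infty$ over $Y$, so we may integrate out $\beta$. We conclude that over $Y$ the direct image of $\varphi_\Omega(\cS)$ along $V$ is $\varphi_\Omega(\cS|_Y)$. The points of Lemma \ref{lem:crit} with $x=0$ lie in
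\[
\cM=\{x=y=0,\ f=c^2w,\ \text{every zero of $c$ is a zero of $w\fn$}\}\subset Y,
\]
which has dimension $n+1$. The following will be proved in \S\ref{sec:van}.

\begin{prop}\label{prop:main}
There is $\delta_1=\delta_1(r,\eta)\in(0,1/4)$ with the following property. Suppose that $\mu_2\leq r$, $\mu_1\leq(2-\eta)n$, $\ell(\mu)\leq(1-\eta)n$ and $\deg\fn\leq\delta_1n$. Then
\[
H^i_c\big(\cM,\varphi_\Omega(\cS_\mu|_Y)\big)=0\qquad\text{for }i>(1-\delta_1)n.
\]
\end{prop}

\begin{cor}\label{cor:main}
Under the same hypotheses, let $\cK$ be a simple constituent of a perverse cohomology sheaf of the direct image of $\jmath_!\cS_\mu$ on $U^2$. Then $H^i\Wh(\cK)=0$ for $i>(1-\delta_1)n-2d$.
\end{cor}

\begin{proof}
Let $\cG$ be the direct image of $\varphi_\Omega(\jmath_!\cS_\mu)$ on $V\setminus0$. It is perverse by the finiteness in Lemma \ref{lem:crit}. Since $\deg f\leq(r+3)n$, that lemma and Proposition \ref{prop:main} give $H^i_c(V\setminus0,\cG)=0$ for $i>(1-\delta_1)n$.

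The complex $\jmath_!\cS_\mu$ is built from $\jmath_{!*}\cS_\mu$ and simple perverse sheaves supported on $f=0$. By exactness, $\varphi_\Omega$ kills the latter over $V\setminus0$. All these pieces are pure, so their direct images on $U^2$ are geometrically sums of shifted simple perverse sheaves. Hence $\mathsf F(\cK)|_{V\setminus0}$ is either zero or a direct summand of $\cG$. The stalk of the perverse sheaf $\mathsf F(\cK)$ at $0$ lies in degrees $\leq0$. Now apply Lemma \ref{lem:wh}.
\end{proof}

\section{Local Models}\label{sec:local}

\subsection{Factorization}
Let $Y_{l,e}\cong\bA^{4l+e}$ be the space of polynomial matrices $M=\mat xbcy$, where $c$ and $b$ are monic of degrees $l$ and $l+e$, and $\deg x,\deg y<l$. Put $f=bc-xy$. This is \eqref{Y} with $N=1$ and $c,f$ monic. It carries the sheaf $\cS$ with $\fn=1$ and $a=2l+e$. For a unit $g$ modulo $c$, put $\Omega_g=\Res(x+gy)\,dt/c$, and write $\Omega=\Omega_1$. The \emph{vertex} at $v$ is the point $c=(t-v)^l$, $f=(t-v)^{2l+e}$, $x=y=0$.

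\begin{lemma}\label{lem:unit}
Suppose that $p>2l+e$. \'Etale locally near the vertex at $v$, there is a change of the coordinate $t$, fixing $v$ and depending on $(c,f,g)$, which transforms $\Omega_g$ into $\Omega$.
\end{lemma}

\begin{proof}
Take $v=0$, and let the new coordinate be $h(t)=h_1t+\dots+h_lt^l$. Define monic $\tilde c,\tilde f$ and units $u_c,u_f$ by $\tilde c(h)=cu_c$ and $\tilde f(h)=fu_f$. Put $\tilde x(h)=xu_c/h'$ and $\tilde y(h)=yu_fh'/u_c$. The value of $\Omega$ at the new point is $\Omega_g$ provided that $u_fh'^2/u_c^2\equiv g\pmod c$. At the vertex this reads $(h/t)^eh'^2\equiv g\pmod{t^l}$. This system is triangular in $h_1,\dots,h_l$, and its diagonal derivatives are unit multiples of $e+2i$ for $1\leq i\leq l$. So it has a solution, and the implicit function theorem applies.
\end{proof}

Choose the coordinate $t$ over $\overline\bF_q$ so that $\infty$ lies in $\fq$. Suppose that a point $P\in Y$ has $c=c_0c_1$ and $f=f_0f_1$, where $c_1,f_1$ are monic polynomials prime to $c_0f_0\fq\fn$. Put
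\[
(x_0,y_0)=(x/c_1,\ yc_1/f_1)\bmod c_0,\qquad(x_1,y_1)=(x/c_0,\ Nyc_0/f_0)\bmod c_1 .
\]
This identifies $Y$ \'etale locally with a product $Y_0\times Y_1$, where $Y_1$ is some $Y_{l,e}$. Writing $P=(P_0,P_1)$, we have $\cS=\cS_0\boxtimes\cS_1$ and
\[
\Omega=\Omega_{g_0}(P_0)+\Omega_{g_1}(P_1),\qquad g_0=f_1/c_1^2,\quad g_1=f_0/(Nc_0^2).
\]
Let $\kappa=\deg c_0$. Let $\mathcal J\to Y_0$ be the family of generalized Jacobians with modulus $\mathrm{div}(c_0)+\infty$, taken in the degree of $g_0$. It has relative dimension $\kappa$. The class of $g_0$ defines a map $\sigma$ to $\mathcal J$ through which $\Omega_{g_0}(P_0)$ factors. Let $\cB=\varphi_{\Omega_{g_0}}(\cS_0)$, a perverse sheaf on $\mathcal J$. Let $\cA=\varphi_{\Omega_{g_1}}(\cS_1)$ on $Y_0\times Y_1$, with the shift that makes $\cS_1$ perverse on $Y_1$.

\begin{lemma}\label{lem:fact}
Suppose that $P_1$ consists of vertices of types $(l_i,e_i)$ at distinct points $v_1,\dots,v_u$, where $e_i\geq1$ and $2l_i+e_i<p$.

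\emph{(a)} Near $P$ there are \'etale coordinates $(P_0,P'_1,\dots,P'_u)$, with $P'_i\in Y_{l_i,e_i}$, in which $\cS$ is an external product and $\Omega_{g_1}=\sum_i\Omega(P'_i)$. In particular $\cA$ is locally the external product of the sheaves $\varphi_\Omega(\cS)$ on the $Y_{l_i,e_i}$.

\emph{(b)} If $u\geq\kappa$, the natural map $\sigma^*\cB[-\kappa]\otimes\cA\to\varphi_\Omega(\cS)$ is an isomorphism near $P$.
\end{lemma}

\begin{proof}
(a) Split $P_1$ in the same way into its parts near the $v_i$, and apply Lemma \ref{lem:unit} to each. Every coordinate change fixing $v_i$ fixes the vertex. So the dependence of the coordinate changes on the point does not affect the differential at $P$, which is invertible. Coordinate changes preserve $\cS$.

(b) Translating $P'_i$ preserves $\cS$ and $\Omega(P'_i)$. At $P$, it changes $\log g_0$ to first order by a nonzero multiple of $1/(t-v_i)$. These vectors span the Lie algebra of the generalized Jacobian, because a nonzero differential with polar divisor of degree at most $\kappa+1$ has fewer than $\kappa$ zeros. So $\sigma$ and the classes of the $P'_i$ modulo translation form a smooth map. The claim follows from (V1).
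\end{proof}

\subsection{Simple Zeros}

\begin{lemma}\label{lem:simple}
For $e=1,2$, the support of $\varphi_\Omega(\cS)$ on $Y_{l,e}$ lies in the set where $x=y=0$, $f=c^2w$, and every zero of $c$ is a zero of $w$. For $e=1$, the function $\Omega$ on the space of full chains modulo translation has a single critical point, which is nondegenerate. The stalk of $\varphi_\Omega(\cS)$ at a vertex is then $\Lambda^{2l+1}E$.
\end{lemma}

\begin{proof}
We may assume that $l\geq1$. At a critical point, $d\Omega$ comes from $\Coh$. So $d\Omega(\dot M)=\Res\tr(\theta\dot M)\,dt$, summed over finite points, for a rational matrix $\theta$ vanishing at $\infty$ such that $\phi=\theta M$ and $\phi'=M\theta$ are polynomial. Since $\Omega$ is the coefficient of $t^{l-1}$ in $x+y$, we have
\[
\theta_{11},\theta_{22}=t^{-l}+O(t^{-l-1}),\qquad\theta_{12}=O(t^{-l-1}),\qquad\theta_{21}=O(t^{-l-e-1}).
\]
Hence $\phi=\phi'=\mat0w10$ with $w$ monic of degree $e$. As in Lemma \ref{lem:crit}, we get $M=x+c\phi$, and each step of the chain divides the corresponding conjugate of $\phi$. If $w$ is squarefree, then $x^2/f$ has no pole and vanishes at $\infty$. If $w=t^2$, then $(ct-x)(ct+x)=t^a$. In both cases $x=0$.

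Let $e=1$. The only critical chain over a vertex is given by the powers of $\phi$. Put $\Pi_z=\mat0{t-z}10$ and $\mathsf n(u)=\mat1u01$. The nearby full chains are
\[
M=\mathsf n(u_0)\Pi_{z_1}\mathsf n(u_1)\cdots\Pi_{z_a}\mathsf n(u_a),
\]
with coordinates $z_1,\dots,z_a,u_1,\dots,u_{a-1}$. The values of $u_0$ and $u_a$ are determined by $\deg x,\deg y<l$. The function $\Omega$ is odd in $u$, and differentiating at $u=0$ gives
\[
\Omega=\sum_{\substack{0<i<a\\i\ \mathrm{even}}}u_i\sum_{j\leq i}(-1)^jz_j+\sum_{\substack{0<i<a\\i\ \mathrm{odd}}}u_i\sum_{j>i}(-1)^jz_j+O(u^3).
\]
The $a-1$ linear forms in $z$ span all differences $z_{j+1}-z_j$. This proves nondegeneracy. Thus $S_a$ acts on the vanishing cycles by a character. A chain with a step of degree two is never critical, so this character is the sign.
\end{proof}

\subsection{Double Zeros}
Let $e=2$ and $a=2l+2<p$. By Lemmas \ref{lem:fact} and \ref{lem:simple}, the support of $\varphi_\Omega(\cS)$ is the union of the \emph{branches}
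\[
w=(t-v)(t-v'),\qquad c=(t-v)^s(t-v')^{s'},\qquad s+s'=l,\quad s\geq s'.
\]
Where $v\neq v'$, the stalk is $\Lambda^{2s+1}E\otimes\Lambda^{2s'+1}E$ in degree $-2$. To find the sections that extend across $v=v'$, we first bound an exponential sum.

\begin{lemma}\label{lem:sum}
Let $\Sigma$ be the sum of $\psi(\Omega)$ over the full chains above $Y_{l,2}(\bF_q)$. As $q\to\infty$ through powers of $p$, we have $|\Sigma|\leq\big(\frac12\binom a{a/2}+o(1)\big)q^a$.
\end{lemma}

\begin{proof}
Let $\Gamma=\PGL_2(\bF_q[t])$ and $K=\PGL_2(\bF_q[[1/t]])$, with principal congruence subgroups $K_i$. Write elements of $K_1$ as $1+k_1/t+k_2/t^2+\cdots$. Put $\gamma=\mat0110$ and $\varpi=\diag(t,1)$. Let $K'\subset K_1$ be the subgroup where $k_1$ is diagonal, with the character $\vartheta=\psi(\tr\gamma k_2)$. The points of $Y_{l,2}(\bF_q)$ are the polynomial matrices in $t^{l+1}\varpi K'\gamma\varpi^{-1}$, and $\psi(\Omega)$ corresponds to $\vartheta$.

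Let $T$ be the sum of the unnormalized Hecke operators at the finite places of degree one. Let $\phi$ be the unit $(K',\vartheta)$-equivariant automorphic function supported on $\Gamma\varpi K'$. Since $\Gamma\cap\varpi K'\varpi^{-1}=1$, we have $\Sigma=(T^a\phi,\gamma\phi)$. Hence $|\Sigma|\leq(T^a\phi,\phi)$.

Let $T_\gamma\cong\bF_q^\times$ be the torus containing $\gamma$. The group $K_1/\ker(\vartheta|_{K_2})$ is the product of a Heisenberg group and a copy of $\bF_q$. So the irreducible representations of $T_\gamma K_1$ above $\vartheta|_{K_2}$ are $\omega\otimes\psi'\otimes\chi$. Here $\omega$ is the Schr\"odinger representation on functions on $\bF_q$, with $T_\gamma$ acting by dilations, and $\psi'$ and $\chi$ are characters of $\bF_q$ and $T_\gamma$. The sets $\Gamma\varpi K_1u$ with $u\in T_\gamma$ are disjoint. Therefore the $\chi$-part of $\phi$ has squared norm $1/(q-1)$ for every $\chi$. All automorphic representations that occur have entire $L$-functions of bounded degree, so $\|T\|\ll q$ on them. We may therefore discard any bounded number of characters $\chi$.

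Consider a $(K_2,\vartheta)$-equivariant function that is nonzero at $\varpi^{2i}k$, where $i\geq1$ and $k\in\PGL_2(\bF_q)$. The stabilizer of this point contains the conjugates by $k$ of the Borel subgroup, of $1+\bF_qt^{-1}e_{12}$ and of $1+\bF_qt^{-2}e_{12}$. The last forces the conjugate Borel subgroup to contain $T_\gamma$. So the representation has a vector fixed by $T_\gamma$ and by a root subgroup of the Heisenberg group, and $\chi=1$. Thus for $\chi\neq1$, the $\chi$-part on bundles of even degree is supported on $\Gamma K$. For each $\psi'$, its multiplicity space is the $\chi$-eigenline of $\omega^*$.

On this line $T^2$ acts as the sum of the left translations by $1+B/t$, over $B\in\mathrm{Mat}_2(\bF_q)$, each counted with the number of $B$-stable lines. Diagonalize $\gamma$ and write $B=z+\mat ubc{-u}$. The number of stable lines is $1+\chi_2(u^2+bc)$, plus $q$ if $B$ is scalar, where $\chi_2$ is the quadratic character. The translation depends on $z$ only through the factor $\psi(-2zu)$, so the sum over $z$ forces $u=0$. In the Schr\"odinger model, $(b,c)$ acts by $\phi(v)\mapsto\psi(\beta c(v+b/2))\phi(v+b)$ for some $\beta\neq0$. Write $g(\cdot)$ for Gauss sums. Summing over $c$, we find that $q^{-2}T^2$ has kernel
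\[
\mathbf 1_{v'=v}+\mathbf 1_{v'=-v}\pm q^{-1}g(\chi_2)\chi_2(v'^2-v^2).
\]
Its eigenvalue is $0$ if $\chi$ is odd. If $\chi=\rho^2$, evaluating two Jacobi sums gives the eigenvalue $2\pm(\zeta+\zeta^{-1})$, where $\zeta=g(\rho)/g(\rho\chi_2)$. The operator $T$ exchanges the parities of the degree, so $T^2$ has the same nonzero spectrum on bundles of odd degree, where $\phi$ is supported. The numbers $\zeta$ equidistribute on the unit circle \cite[Theorem 9.5]{Katz1}. So the mean over $\chi$ of the $(a/2)$th power of the eigenvalue tends to $\frac12\binom a{a/2}$.
\end{proof}

\begin{prop}\label{prop:double}
The stalk of $\cH^{-2}\varphi_\Omega(\cS)$ at a vertex of $Y_{l,2}$ is
\[
\bigoplus_{s+s'=l,\ s\geq s'}E_{(2s+1,2s'+1)} .
\]
The summand indexed by $(s,s')$ maps isomorphically onto the Cartan component on the branch $(s,s')$. It maps to zero on the branches with larger $s$.
\end{prop}

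\begin{proof}
With the vertices removed, each branch is $\bA^1\times\Gm$, and the monodromy on it has order at most $2$. So the stalk equals the space $H$ of global sections. By duality and (V3), the weight space $(1^a)$ of $H$ is dual to $H^{2a}_c$ of $\cL_\psi(-\Omega)$ on the space of full chains, and the higher groups vanish. This group is a quotient of the sum of the top cohomology groups of the branches, so it is pure of weight $2a$. By Lemma \ref{lem:sum} and the trace formula, its dimension is at most $\frac12\binom a{a/2}$. This number equals $\sum_i\big(\binom ai-\binom a{i-1}\big)$, summed over odd $i\leq a/2$, which is the dimension of the same weight space in the displayed sum. It therefore suffices to construct, for each branch, a section whose Cartan component on that branch is nonzero.

For $e=1,2$, let $Q=\{x=y=0,\ c\mid b\}\cong\bA^{l+e}$ inside $Y_{l,e}$. The full chains above any point of $Q$ form a variety of dimension $l$. At a general point, the top cohomology of $\cS$ is $(\Lambda^2E)^{\otimes l}\otimes E^{\otimes e}$, with monodromy $S_l\times S_e$. So the lowest cohomology group of $\cS$ with supports in $Q$, which is spanned by the classes of the components of the inverse image of $Q$, is $\Sym^l(\Lambda^2E)\otimes\Sym^eE$. As $\Omega$ vanishes on $Q$, this group maps to the sections of $\cH^{-e}\varphi_\Omega(\cS)$.

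For $e=1$ this map is nonzero. Indeed, the component $\{z_{2i-1}=z_{2i},\ u_{2i-1}=0\ (i\leq l)\}$ is smooth, passes through the nondegenerate critical point, and has half the dimension modulo translation. In suitable coordinates $\Omega=\sum\alpha_i\beta_i$ and the component is $\{\alpha=0\}$, whose class generates the vanishing cycles. By Pieri's rule the map is a nonzero multiple of $\omega^l\otimes u\mapsto\omega^l\wedge u$, where $\omega\in\Lambda^2E$ and $u\in E$.

For $e=2$, the coordinates of Lemma \ref{lem:fact} respect $Q$. So on the branch $(s,s')$, the section attached to $\omega^l\otimes u^2$ is a nonzero multiple of $(\omega^s\wedge u)\otimes(\omega^{s'}\wedge u)$. The Cartan product of two nonzero vectors is nonzero, as required. The last assertion also follows from Pieri's rule.
\end{proof}

\section{Vanishing of Cohomology}\label{sec:van}

\subsection{A Sheaf on Configuration Spaces}
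Let $X\subset\bA^1$ be a nonempty open set. Let $J$ be a generalized Jacobian of $\bP^1$, of dimension $\kappa$, whose modulus is disjoint from $X$. For $\bk=(k_0,\dots,k_R)$ with sum $k\leq n$, let $X^{(\bk)}=\prod_s\Sym^{k_s}X$ be the space of divisors whose points are coloured by $0,\dots,R$. Let $X^{(\bk)}_{\leq2}$ be the open set where every point has total multiplicity at most $2$. We write $\sigma$ for the Abel--Jacobi map of the total divisor. Throughout this subsection $\cB\in\pD^{\leq0}(J)$ is arbitrary.

\begin{lemma}\label{lem:triv}
Let $\cG$ be a complex on $\Sym^kX$. Suppose that its stalk at a divisor with $k-e$ distinct points lies in degrees $\leq e-2k$, and is zero unless $e\geq j$. Then $H^i_c(\sigma^*\cB\otimes\cG)=0$ for $i>\max(-\kappa-j,\ k/p-k)$.
\end{lemma}

\begin{proof}
On a stratum with given multiplicities, fix the $u_0\leq k/p$ points whose multiplicity is divisible by $p$. In the other $u=k-e-u_0$ variables, $d\sigma$ has maximal rank, as in Lemma \ref{lem:fact}. So the support of $\sigma^*\cH^{-b}\cB$ has dimension at most $\min(u,b+(u-\kappa)^+)$. The stratum therefore contributes only in degrees at most
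\[
2u_0+u+(u-\kappa)^++e-2k=\max(u_0-k,\ -\kappa-e).\qedhere
\]
\end{proof}

Let $\cC^0$ be the external product over $s$ of the symmetric powers of the constant sheaves $\Lambda^{2s+1}E$. At a point where colour $s$ occurs $m_s$ times, its stalk has the factor $\bigotimes_s\Sym^{m_s}\Lambda^{2s+1}E$. Let $\cP\subset\cC^0$ be the subsheaf obtained by taking the Cartan component of each such factor. This component is some $E_\nu$, and $\ell(\nu)$ is the multiplicity of the point.

The duals of these Cartan components form the Pl\"ucker algebra of a partial flag variety. This algebra has a quadratic Gr\"obner basis \cite[Chapter 14]{MS}, so it is Koszul. Hence the Chevalley--Eilenberg complex of its Koszul dual is an equivariant, multigraded, free commutative resolution in which the generators of degree $m$ have homological degree $m-1$. Dualize this resolution and take the tensor product over the points of a divisor. This elementary case of the Koszul duality of \cite{FG} gives an exact sequence
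\[
0\to\cP\to\cC^0\to\cC^1\to\cdots .
\]
Here $\cC^e$ is a sum of direct summands of direct images of constant sheaves under finite maps $X^{k-e}\to X^{(\bk)}$, with one factor $X$ for each generator in a monomial. In particular $\cP[k]$ is perverse.

Let $\cL$ be a rank one local system on $X^{(\bk)}$ whose square is trivial. Its inverse image on $X^k$ is an external product, by the K\"unneth formula modulo $2$. Put $\cP^\vee=\bD(\cP\otimes\cL)$. Its stalk at a divisor with $k-e$ distinct points lies in degrees $\leq e-2k$.

\begin{prop}\label{prop:config}
If $j\geq0$ and $k\geq\max(\ell(\mu),\kappa+n/p)+3j$, then
\[
H^i_c\big(X^{(\bk)}_{\leq2},\sigma^*\cB\otimes\cP^\vee_\mu\big)=0\qquad\text{for }i>-\kappa-j.
\]
\end{prop}

\begin{proof}
\emph{Step 1: for every $\cL$, we have $H^i_c(X^{(\bk)},\cP_\mu^\vee)=0$ for $i>\ell(\mu)-k$.}
Let $\cG$ be the direct image of $\cP_\mu\otimes\cL$ on $\Sym^k\bP^1=\bP^k$. The map is affine and quasi-finite, so $\cG[k]$ is perverse. Fix $v\in X$. Near any divisor, $\cP\otimes\cL$ is the external product of its part at $v$ and the rest. By \eqref{LR}, the stalks of $\cG$ vanish at the divisors containing $(\ell(\mu)+1)v$. These form a linear subspace whose complement is covered by $\ell(\mu)+1$ affine open sets. So $H^i(\bP^k,\cG)$ is the compactly supported cohomology of this complement. By Artin's theorem it vanishes for $i<k-\ell(\mu)$. Now dualize.

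\emph{Step 2: $\sigma_!\cP^\vee_\mu\in\pD^{\leq-\kappa-j}$.}
Call a perverse sheaf on $J$ \emph{quadratic} if it is a shifted rank one local system with trivial square. Such a sheaf is a character sheaf, so its convolution with any complex has only quadratic constituents.

Let $\cK$ be a simple perverse sheaf on $J$, and let $\cL_1$ be a rank one local system on $X$ with trivial square. The convolution $\cK*_!\cL_1[1]$ lies in $\pD^{\leq1}$. We claim that it lies in $\pD^{\leq0}$ unless $\cK$ is quadratic. If it does not, then $\cK(z-\sigma(v))\otimes\cL_1(v)$ on $J\times X$ is pulled back from $J$, by \cite[4.2.6]{BBD}. Iterating, $\cK(z-\sigma(v_1)-\dots-\sigma(v_u))$ is the external product of a translate of $\cK$ with $\cL_1^{\boxtimes u}$. For large $u$, the map $X^u\to J$ is surjective on points and on fundamental groups. So $\cK$ is translation invariant, hence lisse, and its monodromy acts by $\pm1$. This proves the claim.

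Now $\cP^\vee$ is built from the complexes $\bD(\cC^e\otimes\cL)[e]$. If $e\geq j$, the direct image of this complex lies in $\pD^{\leq-\kappa-j}$, by Lemma \ref{lem:triv} applied to all $\cB$. If $e<j$, it is built from summands of convolutions of $k-e$ perverse sheaves on curves, shifted by $k$. All but at most $e$ of these curves are mapped to $J$ by $\sigma$ itself. By the claim, all constituents in degrees above $e-k$ are quadratic, and $e-k\leq-\kappa-j$.

Suppose that the top perverse degree $i$ of $\sigma_!\cP_\mu^\vee$ exceeds $-\kappa-j$. Then the perverse cohomology in degree $i$ has a quadratic quotient. After absorbing it into $\cL$, we get $H_c^{i+\kappa}(X^{(\bk)},\cP_\mu^\vee)\neq0$. This contradicts Step 1.

\emph{Step 3: removing the higher collisions.}
The tensor product of two objects of $\pD^{\leq0}$ has no $H^i_c$ for $i>0$. So Step 2 proves the assertion with $X^{(\bk)}$ in place of $X^{(\bk)}_{\leq2}$. We argue by induction on $j$. The case $j=0$ is Lemma \ref{lem:triv}. For $j\geq1$, it suffices to show that the complement of $X^{(\bk)}_{\leq2}$ has no $H_c^i$ for $i>-\kappa-j-1$.

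Stratify the complement by the coloured multiplicities of the points of multiplicity at least $3$. Let their multiplicities be $m_1,m_2,\dots$, and put $e=\sum(m_i-1)\geq2$. If $e>j$, then Lemma \ref{lem:triv} applies. Otherwise, fix these points and remove them from $X$. Their stalks lie in degrees $\leq-\sum(m_i+1)$, so after integrating over their positions they lower the degree by at least $e$. Since $\sum m_i\leq3(e-1)$, the induction hypothesis and \eqref{LR} apply to the remaining points with $j-e+1$ in place of $j$. The resulting bound is $-\kappa-(j-e+1)-e$, as required.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
Put
\[
\eta_1=\frac\eta{10r+20},\qquad R=\Big\lceil\frac{4(r+3)}{\eta_1}\Big\rceil,\qquad j=\Big\lfloor\frac{\eta n}{10R+30}\Big\rfloor .
\]
Take $p>4R+2$, and take $\delta_1$ smaller than both $\eta_1/4$ and $\eta/(10R+30)$. At a point of $\cM$, call a zero $v$ of $w$ \emph{light} if
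\[
v\notin\fq\fn,\qquad\ord_vw\leq2,\qquad\ord_vc\leq R\,\ord_vw.
\]
Write $w=w_0w_1$ and $c=c_0c_1$, where $w_1$ and $c_1$ are the monic parts at the light zeros. Put $k=\deg w_1$ and $\kappa=\deg c_0$.

\emph{The strata.}
The number of simple zeros outside $\fq\fn$ that are not light is at most $(r+3)n/R\leq\eta_1n/4$. It can only decrease under specialization, and where it is constant, $k$ can only decrease. So fixing this number and $k$ gives locally closed strata. On them the splitting $P=(P_0,P_1)$ is continuous and $\kappa$ is locally constant.

A stratum with $\deg w_0>\eta_1n$ has dimension at most $1+k+\frac12\deg w_0+\eta_1n/4\leq(1-\delta_1)n$, so we may discard it. On any other stratum that meets the support of $\varphi_\Omega(\cS_\mu)$, Lemma \ref{lem:crit} gives $2\kappa\leq\deg\fn+r\deg w_0+\mu_1$, because at most $r$ of the $f_i$ have degree above one. Hence
\begin{equation}\label{room}
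k-\max(\ell(\mu),\kappa)\geq\eta n/3\geq n/p+(2R+5)j .
\end{equation}

Stratify the set of possible $P_0$ by pieces $S$ over which the fibres of $\cB$ lie in $\pD^{\leq-\dim S}$. We have $\dim S+k\leq n+1$. Fix $P_0\in S$. Let $X$ be the complement of the zeros of $f_0\fq\fn$, and let $T$ be the space of possible $P_1$. It is the union of the images of finitely many $X^{(\bk)}_{\leq2}$, where a simple zero has colour $\ord_vc$. Put $\cD=\bD(\cA|_T)[-k]$. We claim that for every $\cB'\in\pD^{\leq0}(J)$ and every $\nu$ with $\ell(\nu)\leq\ell(\mu)$,
\begin{equation}\label{claim}
H^i_c(T,\sigma^*\cB'\otimes\bD\cD_\nu)=0\qquad\text{for }i>-\kappa-j .
\end{equation}

Let us first see that this suffices. The locus where $w_1$ has fewer than $\kappa$ distinct zeros has dimension at most $\dim S+\kappa\leq n+1-j$, so we may discard it. By Lemma \ref{lem:triv}, removing it from $T$ weakens \eqref{claim} by at most one degree. On the rest, Lemma \ref{lem:fact}(b) gives $\varphi_\Omega(\cS)=\sigma^*\cB\otimes\bD\cD[-\kappa-k]$. By \eqref{LR} and \eqref{claim}, the fibre over $P_0$ contributes to the $\mu$-part in degrees at most $k-j+1-\dim S$. Integrating over $S$ gives degrees at most $n+2-j\leq(1-\delta_1)n$.

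\emph{The sheaf $\cH^0\cD$.}
By Lemma \ref{lem:fact}(a), $\cD$ is locally an external product over the zeros of $w_1$. The factor at a simple zero of colour $s$ is $\Lambda^{2s+1}E$ in degree $0$. The factor at a double zero is the $!$-restriction of $\varphi_\Omega(\cS)[-2]$ to the branches with $s\leq R$. Its cohomology sheaves in positive degree are supported on the vertices. Its $\cH^0$ consists of the sections that vanish on the other branches, so its stalk is the sum of the terms with $s\leq R$ in Proposition \ref{prop:double}.

Filter $\cH^0\cD$ by the subsheaves of sections that vanish on all components with $\sum_ss^2k_s$ above a given bound. On the locus of distinct points in $X^{(\bk)}$, our sheaf is $\cC^0\otimes\cL$, where $\cL$ has rank one. The square of $\cL$ is trivial, since $\cL$ comes from the vanishing cycle of a nondegenerate quadratic singularity. By Proposition \ref{prop:double}, the Cartan components extend across each collision of two points. So $\cL$ is unramified there, and by purity it extends to $X^{(\bk)}$. The same proposition shows that the restriction from a stalk to the branches is triangular for our filtration, with the Cartan components on the diagonal. Hence the graded pieces are sums of direct images of sheaves $\cP\otimes\cL$ on the $X^{(\bk)}_{\leq2}$. By Proposition \ref{prop:config} and \eqref{room}, the bound \eqref{claim} holds with $\cH^0\cD$ in place of $\cD$.

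\emph{The sheaves $\cH^b\cD$ with $b>0$.}
By the K\"unneth formula, $\cH^b\cD$ is a sum of pieces in which $e\leq b$ double zeros are marked and carry positive degree, while the other zeros carry degree $0$. If $e\geq j$, then Lemma \ref{lem:triv} applies to the dual of the piece. Let $e<j$, and fix the marked points. The factor at a marked point depends on the other zeros only through its unit $g$, taken to order at most $2R$. By Lemma \ref{lem:unit} it is lisse in $g$. So the piece is the tensor product of a sheaf of the form $\cH^0\cD$, for the other $k-2e$ zeros, with a local system pulled back from a generalized Jacobian $J'$. Here $J'$ surjects smoothly onto $J$ and has dimension $\kappa'\leq\kappa+2Re$.

Absorb the dual of this local system into the inverse image of $\cB'$ on $J'$, which lies in $\pD^{\leq\kappa'-\kappa}$. By \eqref{room}, Proposition \ref{prop:config} applies on $J'$ and bounds the degrees by $-\kappa-j$. Dualizing along the marked positions lowers the degree by $2e$, and integrating over them raises it by at most $2e$. This proves \eqref{claim}, and with it Proposition \ref{prop:main}. \qed

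\section{Moments of Central $L$-values}\label{sec:mom}

\subsection{Proof of Theorem \ref{thmD} for the Harmonic Average}
Let $\delta_1=\delta_1(r,\eta/4)$. We first treat $H=\lambda(\fn)h_ms^+_\mu$, assuming that $\mu_1\leq r$, $\ell(\mu)\leq(1-\eta/2)n$, $m\leq(2-\eta)n$ and $\deg\fn\leq\delta_1n/4$. Let $\Sigma(e)$ be $(H\epsilon\cW,\cW)$, computed over the field with $Q=q^e$ elements. In Step 1 the symbol $\ll$ may depend on everything except $e$, while $O(1)$ in an exponent depends only on $r$.

\emph{Step 1: $\Sigma(e)\ll Q^{-\delta_1n/4}$ for $e\equiv1\bmod d$.}
By Pieri's rule and the Hecke relations, $H$ is a $\mathbb Z[\sqrt q]$-linear combination of operators $\lambda(\fn')s_\nu$ that satisfy the hypotheses of Corollary \ref{cor:main}. Let $[\cK]$ be the corresponding combination of the direct images of the $\jmath_!\cS_\nu$, normalized as in \eqref{kernel}, in the Grothendieck group of Weil sheaves on $U^2$. Its trace function is the kernel of an operator $\tilde H\epsilon$. By the factorization of $\cS$,
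\[
\tilde H=H+\sum_{\rho\neq\emptyset}H_\rho R_\rho .
\]
Here $H_\rho$ is a sum of operators of the same shape as $H$, and $R_\rho$ is the Hecke operator at $\fq$ defined by $(-Q)^{-|\rho|}$ times the trace function of $\cS_\rho$.

The full chains of length $b=|\rho|$ that start from a given bundle and are supported at $\fq$ form a variety of dimension $b$. The trace of $\cS_\rho$ at a point is $\ll Q^u$, where $u$ is the dimension of the space of full chains above that point. Hence $\|R_\rho\|\ll1$. By Lemma \ref{lem:norm}, $\|\tilde H\|\ll Q^{(\deg\fn)/2+O(1)}$ for every $e$. The fibres of $U(\bF_Q)\to\Bun(\bF_Q)$ and the automorphism groups of these bundles have size $Q^{O(1)}$. Therefore
\[
\sum_{u\in U^2(\bF_Q)}|\tr(\mathrm{Frob}_u,[\cK])|^2\ll Q^{n+\deg\fn+O(1)} .
\]
By \cite{Del}, the normalized trace functions of distinct simple perverse sheaves are asymptotically orthonormal on average over $e$. So every simple perverse sheaf $\cK'$ with nonzero coefficient in $[\cK]$ has weight at most $n+\deg\fn+O(1)$. By Corollary \ref{cor:main}, the weights on $\Wh(\cK')$ are at most $\deg\fn-\delta_1n+O(1)$. Thus $(\tilde H\epsilon\cW,\cW)\ll Q^{-\delta_1n/4}$.

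Now let $e\equiv1\bmod d$, so that $\fq$ stays prime. For $\rho\neq\emptyset$, a rational point in the support of $R_\rho$ involves all $d$ geometric points of $\fq$. At each of them the last step of a chain is determined, so $u\leq b-d$. The characteristic function of an Iwahori double coset acts on a newform by $\pm1$. Hence $R_\rho\ll Q^{-d}$ on the new part. The old part is controlled by Lemma \ref{lem:pet}(b). So we may replace $\tilde H$ by $H$.

\emph{Step 2: $\Sigma(1)$ is negligible.}
We claim that $\Sigma(e)=\sum_i\pm\alpha_i^e$ with at most $C^n$ terms. Expand the determinant $s^+_\mu$, and use
\[
1/L^\fq(y)=\sum_{\substack{\fa\fb\ \mathrm{squarefree}\\(\fa\fb,\fq)=1}}\textup{M\"ob}(\fa)\,\lambda(\fa)\,(y/\sqrt Q)^{\deg\fa\fb^2}.
\]
For a squarefree polynomial $a$, the M\"obius function is $(-g(\chi_2))^{-\deg a}\sum_{u\bmod a}\psi(\Res a'u^2/a)$, by the Hasse--Davenport relation. Combine the $O(r)$ Hecke operators by the Hecke relations, and write the kernel of the result as a count of maps $M$. Fix all degrees, and normalize the first nonzero coefficient of $M$. Express coprimality and division with remainder by auxiliary polynomials.

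We obtain $n^{O(1)}$ exponential sums, each multiplied by $\pm$ the $e$th power of a constant. Each is taken over a variety defined by $O(n)$ equations of degree $O(1)$ in $O(n)$ variables, and has a linear phase. The claim follows from Katz's bound for sums of Betti numbers \cite[Theorem 12]{Katz2}.

Group the $\alpha_i$ according to the value of $\alpha_i^d$. By Step 1, every group with $|\alpha_i|>q^{-\delta_1n/4}$ contributes zero to $\Sigma(1)$. So $|\Sigma(1)|\leq C^nq^{-\delta_1n/4}$. By Lemmas \ref{lem:norm} and \ref{lem:pet}, $\langle\epsilon_\pi H(\pi)\rangle$ is negligible.

\emph{Step 3: removing the factor at $o$.}
On a newform $L^\fq$ is a polynomial, and expanding in $1/z$ gives
\[
e_a=\sum_{i\geq0}(-1)^iq^{-1-i/2}\lambda(o^i)\,e^+_{a+2+i}.
\]
Insert this in each row of the determinant $s_\mu$. The terms in which some $i$ exceeds $\delta n$ are negligible. For small $\delta$, every other term is a combination of operators $H$ as above, with total coefficient at most $C^n$. Finally, $L^\fq(z)=L_\pi(z)(1\pm(z/q)^d)$ on a newform, so restoring the Euler factor at $\fq$ has a negligible effect. \qed

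\subsection{Removing the Harmonic Weight}
We record a companion to Theorem \ref{thmD}. Suppose that $m\leq\alpha n$, $\sum_{i\leq r}a_i\leq(2-\alpha)n/4$ and $\deg\fn\leq\delta n$. By Lemmas \ref{lem:norm} and \ref{lem:pet}, up to a negligible error,
\begin{equation}\label{diag}
[\bz^{\mathbf a}]\Big\langle\lambda_\pi(\fn)h_m(\Theta_\pi)\prod_iL_\pi(z_i)\Big\rangle=[\bz^{\mathbf a}y^m]\,G(\fn;\bz;y)
\end{equation}
for the harmonic average.

To pass to the natural average, we insert $L(1,\pi,\Ad)$ as in \cite{KM}. It is a constant multiple of $\sum_{(\fa,\fq)=1}\lambda_\pi(\fa^2)q^{-\deg\fa}$, summed by degree. As $\pi$ is Steinberg at $\fq$, its adjoint $L$-function is a polynomial of degree $O(n)$ that satisfies the Riemann Hypothesis. So truncating the series at degree $\delta n$ has a negligible effect. In the Sato--Tate model, the same series over all $\fa$ converges in $L^2$, with negligible tail, to the density of $\prod_v\mu_v$. The coefficients of $\lambda(\fn)\prod L(z_i)/L(y)$ that occur have $L^2$-norm at most $C^n$. Hence Theorem \ref{thmD} and \eqref{diag} hold for the natural average, with a smaller $\delta$.

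\subsection{Proof of Theorem \ref{thmC}}
Put $\Delta(\bz)=\prod_{i<j}(z_i-z_j)(1-z_iz_j)$, $n'=n+2r-2$ and $\eta=(2-\alpha)/(8r)$. For $\iota\in\mathbb Z/2$, let
\[
P_\iota(\bz)=\Delta(\bz)\Big\langle\epsilon_\pi^\iota\lambda_\pi(\fn)h_m(\Theta_\pi)\prod_iL_\pi(z_i)\Big\rangle,\qquad P^*(\bz)=\Delta(\bz)\,[y^m]G(\fn;\bz;y).
\]
The polynomials $P_\iota$ have degree at most $n'$ in each variable, and the functional equation gives
\begin{equation}\label{flip}
P_0(\bz)=z_S^{n'}P_{|S|}(\bz^S).
\end{equation}
We have three facts about the coefficients of $\bz^{\mathbf a}$.
\begin{enumerate}
\item If all $a_i\leq(1-\eta)n$, the coefficient in $P_1$ is negligible. Indeed, by the dual Cauchy identity, the coefficient of $\bz^{\mathbf b}$ in $\prod_{i<j}(z_i-z_j)\prod_iL_\pi(z_i)$ is $0$ or $\pm s_\mu(\Theta_\pi)$, with $\mu_1\leq r$ and $\ell(\mu)\leq\max b_i$. So Theorem \ref{thmD} applies.
\item If all $a_i\leq2\eta n$, the coefficients in $P_0$ and $P^*$ differ by a negligible amount, by \eqref{diag}.
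\item The function $P^*$ is holomorphic for $|z_i|<q^{1/4}$, and its coefficient is $O(C^nq^{-\sum a_i/8})$.
\end{enumerate}

Consider the coefficient of $\bz^{\mathbf a}$ in $P_0$. Suppose first that some $a_i$ lies strictly between $2\eta n$ and $n'-2\eta n$. Put into $S$ every other index $j$ with $a_j>n'/2$, and include or omit $i$ so that $|S|$ is odd. By \eqref{flip} and (1), the coefficient is negligible. Otherwise, let $S=\{i:a_i>n'/2\}$, and apply (1) if $|S|$ is odd and (2) if it is even. Together with (3), this shows that
\[
P_0(\bz)-\sum_{|S|\ \mathrm{even}}z_S^{n'}P^*(\bz^S)
\]
is negligible for $1/3\leq|z_i|\leq3$. By antisymmetry, it vanishes where $z_i=z_j^{\pm1}$ with $i\neq j$. Divide by $\Delta$, and apply the maximum principle on the circles $|z_i|=\rho_i^{\pm1}$, with distinct $\rho_i\in(2,3)$. This gives \eqref{recipe}. \qed

\section{Weighted Equidistribution and Weighted Low-lying Zeros}\label{sec:zeros}

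From now on $q$ is fixed. Write $A(\fn;\bz)=A(\fn;\bz;0)$ and $\varrho=r(r-1)/2$. With $A$ replaced by $1$, the main term of \eqref{recipe} is the exact average of $h_m(g)\prod_i\det(1-z_ig)$ over $O(n)$ \cite{HPZ}. Moreover $I_n=\int_{O(n)}\det(1-g)^rdg\asymp n^\varrho$ by Selberg's integral, as in \cite{KeS}. We compare the two averages on the torus $|z_i-1|=i/n$, $1\leq i\leq r$, where
\begin{equation}\label{size}
z_S^n\prod_{i<j}(1-z^S_iz^S_j)^{-1}\ll n^\varrho,\qquad A(\fn;\bz^S)=A(\fn;\mathbf 1)+O(1/n).
\end{equation}
Cauchy's formula then gives the comparison at $\bz=\mathbf 1$.

\subsection{Proof of Theorem \ref{thmB}}
For fixed $\fn$, Theorem \ref{thmC} and \eqref{size} give
\begin{equation}\label{lead}
\langle\lambda_\pi(\fn)L(1/2,\pi)^r\rangle=A(\fn;\mathbf 1)I_n+O(n^{\varrho-1}).
\end{equation}
The Euler product shows that $A(1;\mathbf 1)>0$, and that $A(\fp^l;\mathbf 1)/A(1;\mathbf 1)$ is the mean of $\lambda(\fp^l)$ with respect to $\mu_{\fp,r}$. The $\lambda(\fp^l)$ span the polynomials in $\lambda(\fp)\in[-2,2]$, and $L(1/2,\pi)=\det(1-\Theta_\pi)\geq0$. The theorem follows by polynomial approximation. \qed

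\subsection{Proof of Theorem \ref{thmA}}
Take $\fn=1$ and omit it from the notation. We have $\sum_{m\geq1}\tr(\Theta_\pi^m)y^m=-yL'_\pi(y)/L_\pi(y)$. Apply Theorem \ref{thmC} with one more variable $z_0$, and take $-z_0\partial/\partial z_0$ at $z_0=y$. The negative powers of $z_0$ in the main term are negligible, as we see by moving to $|z_0|=q^{-1/8}$. So for $1\leq m\leq\alpha n$, up to a negligible error,
\[
\Big\langle\tr\Theta_\pi^m\prod_{i=1}^rL_\pi(z_i)\Big\rangle=\sum_{S\subset\{1,\dots,r\}}\frac{z_S^n}{\prod_{i<j}(1-u_iu_j)}\cdot\frac1{2\pi i}\oint_{|y|=1/2}K_S(y)\frac{dy}{y^{m+1}},
\]
where $\mathbf u=\bz^S$ and
\[
K_S(y)=\begin{cases}
\displaystyle A(\mathbf u)\Big(\frac{y^2}{1-y^2}-\sum_i\frac{u_iy}{1-u_iy}\Big)-y\,\frac{\partial A}{\partial z_0}(y,\mathbf u;y)&\text{if $|S|$ is even},\\[3mm]
\displaystyle-\frac{y^n}{1-y^2}\prod_i\frac{1-u_iy}{1-u_i/y}\cdot A(1/y,\mathbf u;y)&\text{if $|S|$ is odd}.
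\end{cases}
\]
Move the contour to $|y|=2$, except when $|S|$ is odd and $m\leq n$. The remaining integrals are $O(2^{-m}+2^{-|m-n|})$. The poles crossed lie at $\pm1$ and $u_i^{\pm1}$. At each of them, $y$ coincides with one of the numerator variables of $A$, and the two cancel. So every residue is $A(\bz^{S'})$, for some $S'$, times a bounded factor that does not involve $A$. The same computation holds for $O(n)$ with $A=1$. By \eqref{size} and \eqref{explicit},
\[
\langle L(1/2,\pi)^rD(\pi;\Phi)\rangle=A(\mathbf 1)\int_{O(n)}\det(1-g)^rD(g;\Phi)\,dg+O(n^{\varrho-1}).
\]

By \eqref{lead}, it remains to find the limiting density for the measure $I_n^{-1}\det(1-g)^rdg$. This measure is carried by the component where $\det(-g)=1$. By Weyl's integration formula, the cosines of the $\lfloor n/2\rfloor$ eigenangles in $(0,\pi)$ form a Jacobi ensemble with parameters $r-1/2$ and $\pm1/2$. Its density is $\sum_{k<\lfloor n/2\rfloor}\phi_k(\theta)^2$, where the $\phi_k$ are the orthonormal Jacobi functions on $(0,\pi)$. These are uniformly bounded. Moreover $\phi_k(\theta)=\sqrt{k\theta}\,J_{r-1/2}(k\theta)+o(1)$ as $k\to\infty$ with $k\theta$ bounded \cite[Theorems 7.32.2 and 8.1.1]{Sz}. Putting $\theta=2\pi x/n$ gives \eqref{Wr}, and dominated convergence completes the proof. \qed

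\subsection{Comparison with Fazzari's Kernel}

\begin{lemma}\label{lem:bessel}
The function \eqref{Wr} is the density conjectured in \cite{Faz}. That is, with $k=r-1$, we have $W_r(x)=1+2\int_0^1P(y)\cos(2\pi xy)\,dy$, where
\[
P(y)=-\frac{2k+1}2-k(k+1)\sum_{j=1}^k\frac{(-1)^j}j\binom{k-1}{j-1}\binom{k+j}{j-1}\frac{y^{2j-1}}{2j-1}.
\]
\end{lemma}

\begin{proof}
Let $P_k$ be the Legendre polynomial. Its hypergeometric expansion gives $P'(y)=2P_k'(1-2y^2)$. We have $P_k'=\sum(2l+1)P_l$, summed over $l<k$ with $k-l$ odd, and $\int_0^1P_l(1-2y^2)\,dy=1/(2l+1)$. Hence $P(1)=-(-1)^k/2$. For $x>0$, Gegenbauer's addition formula and integration by parts give
\begin{align*}
(xW_r(x))'&=\pi^2xJ_{k+1/2}(\pi x)^2=2\pi x\int_0^1P_k(1-2y^2)\sin(2\pi xy)\,dy\\
&=1+2P(1)\cos(2\pi x)-2\int_0^1yP'(y)\cos(2\pi xy)\,dy .
\end{align*}
The last expression is the derivative of $x+2x\int_0^1P(y)\cos(2\pi xy)\,dy$.
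\end{proof}

\end{document}
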